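\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\la}{\lessapprox}
\newcommand{\tO}{\widetilde O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\title[Failure of partial regularity in dimension five]{Failure of the Caffarelli--Kohn--Nirenberg theorem in dimension five, and the sharp threshold for $\e$-regularity}
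\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension $d\ge5$ we construct a suitable weak solution of the unforced Navier--Stokes equations in a parabolic cylinder whose singular set has positive Lebesgue measure. It starts from rest, has arbitrarily small energy, and satisfies the local energy equality. Thus interior partial regularity, known for $d=3,4$, is false in all higher dimensions. We also find the threshold for one-scale $\e$-regularity in every dimension $d\geq3$. For $q,m\ge2$, smallness of the velocity in $L^q_tL^m_x$ gives an interior bound, independent of the pressure, if $2/q+d/m<2$, and gives no such bound if $2/q+d/m>2$. In particular, the exponent $5/2$ in the known three-dimensional estimates cannot be lowered. The examples are built from small, fast vortex rings.
\end{abstract}

\maketitle

\section{Introduction}

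Let $Q_\rho=B_\rho\times(-\rho^2,0)\subset\R^d\times\R$ and $Q_\rho(z)=z+Q_\rho$. We consider
\begin{equation}\label{NS}
\pa_tu+u\cdot\na u+\na p=\Delta u,\qquad \dv u=0 .
\end{equation}
A \emph{suitable weak solution} in $Q_1$ is a distributional solution with
$u\in L^\infty_tL^2_x\cap L^2_tH^1_x\cap L^3(Q_1)$ and $p\in L^{3/2}(Q_1)$ that satisfies the local energy inequality
\begin{equation}\label{LEI}
(\pa_t-\Delta)\tfrac12|u|^2+|\na u|^2+\dv\big((\tfrac12|u|^2+p)u\big)\le0 .
\end{equation}
For $d\le4$ the condition $u\in L^3$ follows from the others. A point $z$ is \emph{singular} if $u$ is not essentially bounded in any $Q_\rho(z)$. We write $\curl u$ for the matrix $(\pa_iu_j-\pa_ju_i)$.

\subsection{Previous results}
Following Scheffer \cite{Sch77}, Caffarelli, Kohn and Nirenberg \cite{CKN} proved that for $d=3$ the singular set has zero parabolic Hausdorff measure of dimension $d-2$. Dong and Gu \cite{DG} proved the same for $d=4$; see also \cite{Sch78,Wu}. These theorems are local and assume no boundary conditions. Dong and Gu state the extension to $d\ge5$ as an open problem \cite[\S1]{DG}.

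Partial regularity rests on $\e$-regularity criteria, and one would like to know the weakest condition that forces regularity; this is Question~1 in Kwon's paper \cite{Kwon}. For $d=3$, smallness of $\|u\|_{L^q_tL^m_x}+\|p\|_{L^1}$ suffices if $2/q+3/m<2$, by He, Wang and Zhou \cite{HWZ}. Criteria without pressure go back to Wolf \cite{Wolf}. Wang, Wu and Zhou \cite{WWZ} reached $L^m(Q_1)$ with $m>5/2$. Kwon \cite{Kwon} obtained an interior estimate for all $q,m>2$ with $2/q+3/m<2$, and Li, Wang and Zhou \cite{LWZ} extended the criterion to $q\ge2$, $2/q+3/m<2$. We know of no earlier example showing that the restriction on $2/q+3/m$ is needed. For $d\ge5$, the criteria in \cite{DD,LW} were developed for solutions that obey a scale-invariant a priori bound.

\subsection{Results}
Our main theorem answers the question of Dong and Gu in the negative.

\begin{theorem}\label{T1}
Let $d\ge5$ and $\delta>0$, and let $\Sigma\subset(-1,0)$ be nonempty, compact and nowhere dense. There is a suitable weak solution of \eqref{NS} in $Q_1$ with the following properties.
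\begin{enumerate}
\item[(a)] Its singular set is exactly $B_1\times\Sigma$. The vorticity is also unbounded in every $Q_\rho(z)$ with $z\in B_1\times\Sigma$.
\item[(b)] Equality holds in \eqref{LEI}. Moreover $u\in C([-1,0];L^2(B_1))$, $u=0$ near $t=-1$, and
\[
\|u\|_{L^\infty_tL^2_x(Q_1)}+\|\na u\|_{L^2(Q_1)}+\|u\|_{L^3(Q_1)}+\|p\|_{L^{3/2}(Q_1)}\le\delta .
\]
\item[(c)] $u\in L^m(Q_1)$ for every $m<(d+2)/2$.
\end{enumerate}
\end{theorem}

If $\Sigma$ is a Cantor set of positive measure, the singular set has positive Lebesgue measure in space-time. By Lebesgue's differentiation theorem, almost every singular point $z$ then satisfies
\[
\rho^{2-d}\int_{Q_\rho(z)}|\na u|^2+\rho^{1-d}\int_{Q_\rho(z)}\big(|u|^3+|p|^{3/2}\big)\longrightarrow0\qquad(\rho\to0).
\]
So both classical $\e$-regularity criteria fail as well.

The next two theorems locate the threshold in every dimension.

\begin{theorem}\label{T2}
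Let $d\ge3$ and $q,m\in[2,\infty]$ with $2/q+d/m<2$. There are $\e_0,C>0$, depending only on $d,q,m$, such that every suitable weak solution in $Q_1$ with $\|u\|_{L^q_tL^m_x(Q_1)}\le\e_0$ satisfies
\[
\|u(t)\|_{W^{1,\infty}(B_{1/2})}\le C+C\|u(t)\|_{L^1(B_1)}\qquad\text{for a.e. }t\in(-\tfrac14,0).
\]
\end{theorem}

\begin{theorem}\label{T3}
Let $d\ge3$ and $q,m\in[1,\infty]$ with $2/q+d/m>2$. There are bounded suitable weak solutions $(u_j,p_j)$ in $Q_1$ such that
\[
\|u_j\|_{L^q_tL^m_x(Q_1)}+\|u_j\|_{L^\infty_tL^1_x(Q_1)}+\|p_j\|_{L^1(Q_1)}\to0,\qquad \|u_j\|_{L^\infty(Q_{1/2})}\to\infty .
\]
If $d\ge5$, the solution in Theorem~\ref{T1} can be chosen with $\|u\|_{L^q_tL^m_x(Q_1)}\le\delta$.
\end{theorem}

For $d=3$, Theorem~\ref{T2} is essentially known, and Theorem~\ref{T3} shows that the threshold $2/q+3/m=2$ in Kwon's estimate is sharp. The point of Theorem~\ref{T2} is that it holds in all dimensions. By the usual Vitali covering argument, it implies that a suitable weak solution with $u\in L^m(Q_1)$, $(d+2)/2<m\le d+2$, has a singular set of zero parabolic Hausdorff measure of dimension $d+2-m$. In view of Theorem~\ref{T1}(c), the exponent $(d+2)/2$ is therefore the exact threshold for partial regularity when $d\ge5$.

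\subsection*{Scope}
Theorem~\ref{T1} is local, like the statement it disproves. The singularities are produced by what enters through the lateral boundary, and we do not claim blow-up for the Cauchy problem with smooth data. The recent three-dimensional blow-up constructions with a smooth force \cite{OAI,LR} concern that different question. For $d=3,4$, Theorem~\ref{T3} disproves the interior estimate but does not produce a singular suitable solution. We do not decide the borderline case $2/q+d/m=2$.

\subsection{The mechanism}
A vortex ring of size $a$ and speed $V$ should survive viscosity for a time of order $a^2$. It can therefore cross the unit ball if $V$ is slightly larger than $a^{-2}$. Its $L^q_tL^m_x$ norm during the crossing is about
\[
V^{1-1/q}a^{d/m}\approx a^{2/q+d/m-2},
\]
and its energy is about $a^{d-4}$. For $d\ge5$ we can thus send infinitely many rings through the ball with finite total energy.

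Section~\ref{S2} proves that rings do live this long. We follow the strategy of Gallay and \v Sver\'ak \cite{GS1,GS2} and Dolce and Gallay \cite{DoGa}: a high-order expansion around a Gaussian core, a functional relation between stream function and vorticity, and Arnold's quadratic form. Starting from singular data, those papers follow three-dimensional rings for $\mathrm{Re}^\sigma$ advection times with $\sigma$ small \cite{GS2}, and planar dipoles for any $\sigma<1$ \cite{DoGa}. We need rings in every dimension with $\sigma$ close to $1$. A short proof is possible because we may choose the initial data, and because a separate confinement estimate controls the vorticity outside the core.

In Section~\ref{S3}, a control argument returns the fluid in the ball exactly to rest after each ring, so that different rings never interact. Section~\ref{S4} proves Theorem~\ref{T2} and is independent of the rest.

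\section{A long-lived vortex ring}\label{S2}

\begin{theorem}\label{T4}
Fix integers $d\ge3$ and $n\ge2$. For small $\e>0$ put $\nu=\e^n$ and $T=\e/\nu$. There is a solution $u\in\bigcap_jC^\infty([0,T];H^j(\R^d))$ of the unforced Navier--Stokes equations with viscosity $\nu$, a $C^1$ function $Z$ with $Z(0)=0$ and $\dot Z\ge\e$, and a splitting $u=u^\inn+u^\out$ into divergence-free fields, with the following properties. Let $\mathcal B(t)$ be the ball of radius $2/\e$ about $Z(t)e_d$. For $0\le t\le T$:
\begin{enumerate}
\item[(i)] $\curl u(0)$ is supported in $\mathcal B(0)$, $\curl u^\inn(t)$ is supported in $\mathcal B(t)$, and
\[
|u^\inn(X,t)|\le C\big(1+\e|X-Z(t)e_d|\big)^{-d};
\]
\item[(ii)] $\|u^\out(t)\|_{H^j}\le C_{j,N}\,\e^N$ for all $j$ and $N$;
\item[(iii)] $\sup_{\mathcal B(t)}|u(t)|\ge c$ and $\sup_{\mathcal B(t)}|\curl u(t)|\ge c$.
\end{enumerate}
The positive constants are independent of $\e$ and $t$.
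\end{theorem}

Throughout this section $k=d-2$ and $\ell=\log(1/\e)$. We write $f\la g$ for $f\le C\ell^Cg$, and $f=\tO(g)$ for $|f|\la g$. A quantity is \emph{negligible} if it is $O(\e^N)$ for every $N$. An example is $e^{-c\ell^2}$.

\subsection{The equations}
Write $X=(X',z)\in\R^{d-1}\times\R$ and $r=|X'|$. The class of $O(d-1)$-equivariant fields $u=u_re_r+u_ze_d$ is preserved by the equations. The scalar vorticity $\omega=\pa_zu_r-\pa_ru_z$ satisfies
\begin{equation}\label{vort}
\pa_t\omega+\pa_r(u_r\omega)+\pa_z(u_z\omega)=\nu\big(\pa_r^2\omega+\pa_z^2\omega+\pa_r(k\omega/r)\big).
\end{equation}
Our initial vorticity will be smooth, nonnegative and compactly supported in $\{r>0\}$. We use three standard facts about the local smooth solution, which continues as long as $u$ is bounded.

First, $\curl u$ is a Schwartz function, because it solves a linear parabolic system with smooth bounded coefficients. Second, $\omega\ge0$. This is the maximum principle for $\eta=\omega/r$, which solves
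\[
\pa_t\eta+u\cdot\na\eta-(k-1)(u_r/r)\eta=\nu\Delta_{\R^{d+2}}\eta .
\]
Third, the impulse $\int r^{k+1}\omega\,dr\,dz$ is conserved.

We use moving coordinates $x=(x_1,x_2)$, with $r=\e^{-1}+x_1$ and $z=Z(t)+x_2$. Put
\[
b=(1+\e x_1)^k,\qquad \Pi=\int_0^{x_1}b,\qquad Df=\Delta f+\pa_1\Big(\frac{k\e f}{1+\e x_1}\Big),\qquad \{f,g\}=\pa_1f\,\pa_2g-\pa_2f\,\pa_1g .
\]
Writing $(u_r,u_z)=b^{-1}\na^\perp\psi$ with $\na^\perp=(-\pa_2,\pa_1)$, we obtain
\begin{equation}\label{mov}
\pa_t\omega+\{\psi-\dot Z\Pi,\omega/b\}=\nu D\omega,\qquad -\dv(b^{-1}\na\psi)=\omega .
\end{equation}
We will often use that $\int f\{g,h\}$ is invariant under cyclic permutations when one of the three functions has compact support.

The stream function of a compactly supported vorticity $f$ is $Kf=\int K(\cdot,y)f(y)\,dy$, where
\[
K(x,y)=\frac{\sqrt{b(x)b(y)}}{2\pi}\,\mathcal Q_{k/2}\Big(1+\frac{\e^2|x-y|^2}{2(1+\e x_1)(1+\e y_1)}\Big)
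\]
and $\mathcal Q_\mu$ is the Legendre function of the second kind. Indeed, the substitution $\psi=r^{k/2}\phi$ turns the elliptic operator in \eqref{mov} into $-\Delta_{\mathbb H^2}+\frac k2(\frac k2+1)$, whose Green function is $\frac1{2\pi}\mathcal Q_{k/2}(\cosh\operatorname{dist})$. The operator $K$ is symmetric, and it commutes with $\pa_2$ and with the reflection $x_2\mapsto-x_2$.

Let $P_\mu$ be the Legendre function of the first kind. Since $\mathcal Q_\mu(1+\lambda)+\frac12P_\mu(1+\lambda)\log\lambda$ is analytic at $\lambda=0$, we have
\begin{equation}\label{ker}
K(x,y)=\alpha(\e x,\e y)\,(\ell-\log|x-y|)+\beta(\e x,\e y).
\end{equation}
Here $\alpha,\beta$ are analytic near the origin, and $2\pi\alpha(x,y)=1+\frac k2(x_1+y_1)+O(|x|^2+|y|^2)$.

\subsection{The Gaussian vortex}
For $\tau\in[1,2]$ and $x\in\R^2$, with polar coordinates $(\rho,\theta)$, set
\[
s=\frac{|x|^2}{4\tau},\quad G=\frac{e^{-s}}{4\pi\tau},\quad \cN f=-\frac1{2\pi}\log|\cdot|*f,\quad \Psi_0=\cN G,\quad W_0=\frac{\pa_\rho\Psi_0}{\pa_\rho G}=\tau\,\frac{e^s-1}s .
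\]
Let $\|f\|_*^2=\int W_0f^2$ and $\cA_0(f)=\|f\|_*^2-\int f\cN f$. Note that $W_0\ge1$. The next two lemmas are known in essence \cite{GS1,GS2}; we include proofs.

\begin{lemma}\label{coer}
We have $\|f\|_*^2\le C\cA_0(f)+C|\int f|^2+C|\int xf|^2$. If $f$ has zero circular means, then $\cA_0(f)\ge0$, with equality exactly on $\operatorname{span}(\pa_1G,\pa_2G)$.
\end{lemma}

\begin{proof}
By scaling we may take $\tau=1$. The form $\int f\cN f$ is compact for $\|\cdot\|_*$, since its kernel is Hilbert--Schmidt. It does not couple radial functions to functions with zero circular means. If $\int f=0$, it equals $\int|\na\varphi|^2$, where $\varphi=\cN f$.

Suppose $f$ has zero circular means. The function $\eta=-\pa_\rho\Psi_0>0$ solves $-\eta''-\eta'/\rho+\eta/\rho^2=\eta/W_0$. Hence
\[
\int|\na\varphi|^2-\int\frac{\varphi^2}{W_0}=\int\eta^2\Big|\pa_\rho\frac\varphi\eta\Big|^2+\int\frac{|\pa_\theta\varphi|^2-\varphi^2}{\rho^2}\ge0,
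\]
with equality only if $\varphi\in\operatorname{span}(\pa_1\Psi_0,\pa_2\Psi_0)$. Together with $\int f\varphi\le\|f\|_*(\int\varphi^2/W_0)^{1/2}$ and $W_0\na G=\na\Psi_0$, this gives the second assertion.

Suppose $f$ is radial and $\int f=0$. Let $M(s)=\int_{|x|^2<4s}f$, so that $M(0)=M(\infty)=0$ and
\[
4\pi\|f\|_*^2=\int_0^\infty W_0M'^2\,ds,\qquad 4\pi\int|\na\varphi|^2=\int_0^\infty\frac{M^2}s\,ds .
\]
The positive function $\mu=se^{-s}$ satisfies
\[
-(W_0\mu')'=e^{-s}\Big(1+\frac{e^s-1-s}{s^2}\Big)\ge\frac{3\mu}{2s}.
\]
Testing with $M^2/\mu$, first for compactly supported $M$, gives $\int W_0M'^2\ge\frac32\int M^2/s$. Thus $\cA_0(f)\ge\frac13\|f\|_*^2$.

So $\cA_0$ is positive definite on the subspace $\{\int f=0,\ \int xf=0\}$. By compactness it is coercive there, and the first assertion follows.
\end{proof}

Let $\cT$ be the space of smooth functions of $(x,\tau)\in\R^2\times[1,2]$ each of whose derivatives is polynomially bounded, and let $\cZ=G\cT$. The space $\cZ$ is stable under differentiation, circular averaging and multiplication by $\cT$. It is also stable under the Duhamel operator $f\mapsto\int_1^\tau e^{(\tau-\sigma)\Delta}f(\sigma)\,d\sigma$, because completing the square gives
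\[
e^{(\tau-\sigma)\Delta}\big(\langle x\rangle^NG(\sigma)\big)\le C_N\langle x\rangle^NG(\tau).
\]
Below, ``even'' and ``odd'' refer to $x_2$. Define
\[
\Lambda f=\{\Psi_0,f\}+\{\cN f,G\}=-\frac G{2\tau}\,\pa_\theta(W_0f-\cN f).
\]
This operator annihilates radial functions and $\pa_1G$.

\begin{lemma}\label{inv}
Let $F\in\cZ$ have zero circular means and satisfy $\int xF=0$ for all $\tau$. Then $\Lambda f=F$ has a solution $f\in\cZ$. If $F$ is even or odd, $f$ can be chosen with the opposite parity.
\end{lemma}

\begin{proof}
Let $R_\theta$ denote rotation by the angle $\theta$, and put
\[
g(x)=-\frac\tau\pi\int_0^{2\pi}\theta\,(F/G)(R_\theta x)\,d\theta .
\]
Then $g\in\cT$ has zero circular means and $\pa_\theta g=-2\tau F/G$. It suffices to solve $f-W_0^{-1}\cN f=W_0^{-1}g$ among functions in $L^2(W_0\,dx)$ with zero circular means. By Lemma~\ref{coer} and the Fredholm alternative, this is possible if $\int g\na G=0$. That condition follows from $\int xF=0$ by integrating by parts in $\theta$.

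Take the solution orthogonal to the kernel; it has the stated parity. The function $\varphi=\cN f$ is bounded and solves $-\Delta\varphi=W_0^{-1}(g+\varphi)$, so all its derivatives are bounded. Since $W_0^{-1}\in\cZ$, the function $f=W_0^{-1}(g+\varphi)$ satisfies the required bounds in $x$. Rescaling $x$ by $\sqrt\tau$ makes the solution operator independent of $\tau$, up to a factor. Hence the same bounds hold for the $\tau$-derivatives.
\end{proof}

\subsection{The approximate solution}
Let $\D=\{|x|\le\ell+1\}$. Let $0\le\chi\le1$ be a radial cutoff supported in the interior of $\D$, equal to $1$ for $|x|\le\ell$, with derivatives bounded uniformly in $\e$. We put $\tau=1+\nu t$.

\begin{proposition}\label{app}
There are smooth functions $A,H,\Psi,W$ on $\D\times[1,2]$ and a speed $U(\tau)=\frac{k}{4\pi}\e\ell+O(\e)$ with the following properties. The functions $A/G-1$ and $H/G$ are $\tO(\e)$, as is each of their derivatives. The function $\bar\omega=A+\nu H$ satisfies
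\begin{equation}\label{res}
\mathcal R:=\pa_t\bar\omega+\{K(\chi\bar\omega)-U\Pi,\bar\omega/b\}-\nu D\bar\omega=\tO(\nu^2G).
\end{equation}
For each $\tau$, both $\Psi$ and $W$ are functions of $\Xi:=A/b$, and
\begin{gather}
\na\Psi=W\na\Xi,\qquad \na\big(K(\chi A)-U\Pi-\Psi\big)=\tO(\nu^2),\label{rel}\\
\na(\Psi-\Psi_0)=\tO(\e),\qquad W=W_0(1+\tO(\e)),\qquad |\na W|+|\pa_\tau W|\la W.\label{wt}
\end{gather}
\end{proposition}

\begin{proof}
We first work with formal power series in $\e$ whose coefficients are polynomials in $\ell$. By \eqref{ker}, $K=\sum\e^jK_j$, where each $K_j$ maps $\cZ$ to $\cT$ and preserves parity. Also $\na K_0=\na\cN$. The expansions of $1/b$, $\Pi$ and $D$ have coefficients that are polynomials in $x_1$.

\emph{The expansion.} We look for
\[
A=G+\sum_{j\ge1}\e^jA_j,\qquad H=\sum_{j\ge1}\e^jH_j,\qquad U=\sum_{j\ge1}\e^jU_j(\tau),
\]
with $A_j\in\cZ[\ell]$ even and $H_j\in\cZ[\ell]$ odd, such that
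\begin{gather}
\{KA-U\Pi,A/b\}=0,\label{E}\\
\pa_\tau A-DA+\{KA-U\Pi,H/b\}+\{KH,A/b\}=0.\label{O}
\end{gather}
Both equations hold at order zero. Suppose that the terms of order less than $j$ have been chosen.

At order $j$, equation \eqref{E} reads $\Lambda A_j=F_j+U_j\pa_2G$, where $F_j\in\cZ[\ell]$ is known and odd. By oddness, the right side has zero circular means and zero $x_1$-moment. The choice $U_j=\int x_2F_j$ removes its $x_2$-moment. Lemma~\ref{inv} then gives an even solution $A_j^0$. We take
\[
A_j=A_j^0+C_j+c_j(\tau)\pa_1G,
\]
with $C_j$ radial. This solves the same equation for any $C_j$ and $c_j$.

At order $j$, equation \eqref{O} now reads
\[
(\pa_\tau-\Delta)C_j+c_j'\,\pa_1G+\Lambda H_j=\widetilde F_j,
\]
where $\widetilde F_j\in\cZ[\ell]$ is known and even. Let $C_j$ be the Duhamel integral of the circular mean of $\widetilde F_j$, and let $c_j'=-\int x_1\widetilde F_j$ with $c_j(1)=0$. What remains is even and has zero circular means and zero first moments. Lemma~\ref{inv} gives an odd $H_j$, which completes the induction.

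By \eqref{ker}, the part of $K_1G$ containing $\ell$ is $\frac{k\ell}{4\pi}x_1$. Hence $U_1=\frac{k\ell}{4\pi}+O(1)$.

\emph{The functional relation.} Put $h=-\log(4\pi\tau A/b)=s+\sum_{j\ge1}\e^jh_j$, with $h_j\in\cT[\ell]$. By \eqref{E}, $\{KA-U\Pi,h\}=0$. We claim that
\begin{equation}\label{formal}
KA-U\Pi=\sum_{j\ge0}\e^j\Phi_j(h,\tau).
\end{equation}
Here the $\Phi_j$ are smooth on $[-1,\infty)\times[1,2]$, polynomial in $\ell$, and have polynomially bounded derivatives. The compositions are defined by Taylor expansion about $s$.

Indeed, suppose that subtracting the terms with index less than $j$ leaves $\e^jY_j+O(\e^{j+1})$. Taking the bracket with $h$ gives $\{Y_j,s\}=0$. So $Y_j\in\cT[\ell]$ is radial, and is therefore a smooth function $\Phi_j$ of $(s,\tau)$ for $s\ge0$. Extending it smoothly to $s\ge-1$ proves the claim. Note that $-\pa_s\Phi_0=(1-e^{-s})/(4\pi s)=GW_0$.

\emph{Truncation.} Truncate $A$, $H$, $U$ and $\Phi=\sum\e^j\Phi_j$ after order $2n$. With these actual functions, define on $\D$
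\[
h=-\log(4\pi\tau\Xi),\qquad \Psi=\Phi(h,\tau),\qquad W=-\pa_h\Phi(h,\tau)/\Xi .
\]
Every element of $\cT$ is $\tO(1)$ on $\D$. For $f\in\cZ$, Taylor's formula in \eqref{ker} gives
\[
\na K(\chi f)=\sum_{j\le2n}\e^j\na K_jf+\tO(\e^{2n+1})\quad\text{on }\D,
\]
since the contribution of $(1-\chi)f$ to $\na K_jf$ is negligible. Hence \eqref{E} and \eqref{O} hold up to $\tO(\nu^2G)$, and the gradient of \eqref{formal} holds up to $\tO(\nu^2)$.

The residual $\mathcal R$ is the left side of \eqref{E}, plus $\nu$ times the left side of \eqref{O}, plus
\[
\nu^2\big(\pa_\tau H-DH+\{K(\chi H),H/b\}\big).
\]
This proves \eqref{res}. Finally, \eqref{rel} and \eqref{wt} follow from the definitions, from $h=s+\tO(\e)$, and from the formula for $\pa_s\Phi_0$.
\end{proof}

\subsection{Proof of Theorem~\ref{T4}}
For $0\le t\le T$ we have $1\le\tau\le1+\e$. Let $u$ be the solution with initial vorticity $\chi\bar\omega|_{t=0}\ge0$. Put
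\[
w=\chi(\omega-\bar\omega),\qquad \xi=w/b,\qquad \varphi=Kw,\qquad a=\int x_2w\,dx .
\]
We define the moving frame by
\[
\dot Z=U+a,\qquad Z(0)=0 .
\]
This is an ordinary differential equation whose right side is Lipschitz in $Z$, so it can be solved as long as $u$ is smooth.

Let $u^\inn$ be the velocity with vorticity $\chi\omega$. Let $u^\out=u-u^\inn$, with stream function $\psi^\out$. On $\D$ we write $\psi-\dot Z\Pi=\Psi+\Theta$, so that
\begin{equation}\label{Theta}
\Theta=\big(K(\chi A)-U\Pi-\Psi\big)+\nu K(\chi H)+\varphi-a\Pi+\psi^\out .
\end{equation}
We argue by continuity. Assume that on some interval $[0,T_*]\subset[0,T]$,
\begin{equation}\label{boot}
\|u\|_{L^\infty(\R^d)}\le\e^{-1},\qquad \|\na\Theta\|_{L^\infty(\D)}\le\nu .
\end{equation}
We will improve these bounds to $C$ and $\tO(\e\nu)$, uniformly in $T_*$. At $t=0$, the functions $w$ and $(1-\chi)\omega$ are Gaussian tails supported in $\ell\le|x|\le\ell+1$. They are negligible in $\|\cdot\|_*$ and in every $C^j$. So the estimates of Step~5 apply at $t=0$, and \eqref{boot} holds strictly there.

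\medskip\noindent\textbf{Step 1: the vorticity outside the core.}
For $j\ge1$, the standard energy estimate is
\[
\frac d{dt}\|u\|_{\dot H^j}^2+\nu\|u\|_{\dot H^{j+1}}^2\le C_j\nu^{-1}\|u\|_\infty^2\|u\|_{\dot H^j}^2 .
\]
We also have $\|u\|_{\dot H^{j+1}}\ge\|u\|_{\dot H^j}^{1+1/j}\|u\|_2^{-1/j}$, and $\|u\|_2$ is nonincreasing. Therefore
\begin{equation}\label{poly}
\|u(t)\|_{H^j}\le\e^{-C_j}\quad\text{on }[0,T_*].
\end{equation}

Let $\vartheta$ be a smooth nondecreasing function with uniformly bounded derivatives, such that $\vartheta(h)=h$ for $h\le0.24\,\ell^2-1$ and $\vartheta$ is constant for $h\ge0.24\,\ell^2$. Put $\phi=\exp(\frac45\vartheta(h))$. Since $h=|x|^2/4+o(1)$ on $\D$, the function $\phi$ is constant for $|x|\ge0.99\,\ell$. Extend it by this constant to the half-plane $r>0$.

Both $\Psi$ and $\phi$ are functions of $h$, so $\{\Psi,\phi\}=0$. Multiply \eqref{mov} by $\phi$ and integrate. The boundary term on the axis is $-(k+1)\nu\int\phi\,\pa_r\omega|_{r=0}\,dz\le0$. Using $\omega\ge0$ and \eqref{boot}, we get
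\[
\frac d{dt}\int\phi\,\omega\le\int\omega\big(\nu\pa_\tau\phi+b^{-1}\{\Theta,\phi\}+\nu D^*\phi\big)\la\nu\int\phi\,\omega .
\]
Initially $\int\phi\,\omega\le C$, and $\nu T=\e$. Thus $\int\phi\,\omega\le C$ on $[0,T_*]$, and
\begin{equation}\label{conf}
\int_{|x|\ge0.99\ell}\omega\,dx\le Ce^{-0.19\ell^2}.
\end{equation}

On unit discs we have $\|\omega\|_{C^1}\le C\|\omega\|_{L^1}^{1-\lambda}\|\omega\|_{C^j}^\lambda$, where $\lambda\to0$ as $j\to\infty$. So \eqref{poly} and \eqref{conf} give
\begin{equation}\label{ann}
|\omega|+|\na\omega|\le e^{-0.18\ell^2}\qquad\text{for }\ell\le|x|\le\ell+1 .
\end{equation}
The same bound holds for $\bar\omega$.

By \eqref{conf}, conservation of impulse and H\"older's inequality, $\int r^k(1-\chi)\omega\,dr\,dz$ is negligible. That is, $\curl u^\out=(1-\chi)\curl u$ is negligible in $L^1(\R^d)$. By interpolation with \eqref{poly}, it is negligible in every $H^j$. Since $d\ge3$, we have $\|u^\out\|_{H^j}\le C\|\curl u^\out\|_{L^1\cap H^j}$. This proves (ii) on $[0,T_*]$.

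\medskip\noindent\textbf{Step 2: the equation for $w$.}
Subtracting \eqref{res} from \eqref{mov} and multiplying by $\chi$ gives
\begin{equation}\label{weq}
\pa_tw+\{\Psi+\Theta,\xi\}+\chi\{\varphi-a\Pi,\Xi\}=\nu Dw+F,
\end{equation}
where
\begin{align*}
F={}&-\chi\mathcal R-\nu\chi\{\varphi-a\Pi,H/b\}-\chi\{\psi^\out,\bar\omega/b\}\\
&+b^{-1}(\omega-\bar\omega)\{\Psi+\Theta,\chi\}+\nu[\chi,D](\omega-\bar\omega).
\end{align*}
By \eqref{ker}, $|K|+|\na_xK|\la|x-y|^{-1}$ on $\D\times\D$. Hence $|a|+\|\varphi\|_{H^1(\D)}\la\|w\|_2\le\|w\|_*$.

The third term of $F$ is negligible in $\|\cdot\|_*$ by (ii). So are the last two, by \eqref{ann} and the bound $W_0^{1/2}\le e^{0.13\ell^2}$ on $\D$. Therefore
\begin{equation}\label{F}
\|F\|_*\la\nu^2+\nu\|w\|_* .
\end{equation}

\medskip\noindent\textbf{Step 3: Arnold's quadratic form.}
Let $\cA=\int(Ww^2/b-wKw)$ and $g=W\xi-\varphi$. Then
\[
\tfrac12\dot\cA=\int g\,\pa_tw+\tO(\nu\|w\|_*^2).
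\]
We insert \eqref{weq} and estimate the terms in turn.

Since $\na\Psi=W\na\Xi$ and $\{\Xi,W\}=0$, we have $\{\Psi,\xi\}=\{\Xi,W\xi\}$. The cyclic identity gives
\[
\int g\big(\{\Psi,\xi\}+\chi\{\varphi,\Xi\}\big)=\int(\chi-1)W\xi\{\varphi,\Xi\}-\frac12\int\varphi^2\{\Xi,\chi\}.
\]
Both integrands on the right are supported in $|x|\ge\ell$, where $G$ and $W_0^{-1}$ are negligible. Also $W|\na\Xi|\la1$. So this term is a negligible multiple of $\|w\|_*^2$.

For the term containing $a$, we use $\{\Pi,\Xi\}=\pa_2A$ and \eqref{rel}:
\[
\int g\chi\,\pa_2A=\int w\big(\chi\pa_2\Psi-\pa_2K(\chi A)+K(A\pa_2\chi)\big)=\tO(\nu^2\|w\|_*).
\]
By \eqref{boot} and \eqref{wt},
\[
\int g\{\Theta,\xi\}=-\frac12\int\xi^2\{\Theta,W\}+\int\xi\{\Theta,\varphi\}=\tO(\nu\|w\|_*^2).
\]
Integration by parts gives
\[
\int g\,Dw\le-\tfrac12\|\na w\|_*^2+\tO\big(\|w\|_*\|\na w\|_*+\|w\|_*^2\big)\la\|w\|_*^2 .
\]
Finally, $|\int gF|\la\|w\|_*\|F\|_*$. Altogether, $\dot\cA\la\nu\|w\|_*^2+\nu^2\|w\|_*$.

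Put $M=\sup_{[0,T_*]}\|w\|_*$. Since $\cA(0)$ is negligible and $\nu T=\e$, we conclude that
\begin{equation}\label{Abd}
\cA(t)\la\e M^2+\e\nu M+\e^2\nu^2 .
\end{equation}

\medskip\noindent\textbf{Step 4: the three moments.}
For $\zeta\in\{1,\Pi,x_2\}$, equations \eqref{weq}, \eqref{boot} and \eqref{F} give
\[
\frac d{dt}\int\zeta w=-\int\xi\{\zeta,\Psi\}-\int\chi\,\Xi\{\zeta,\varphi-a\Pi\}+\tO(\nu^2+\nu M).
\]
For $\zeta=1$, the two integrals vanish. For $\zeta=\Pi$, they contribute
\[
-\int w\,\pa_2\Psi-\int\chi A\,\pa_2\varphi=\int w\,\pa_2\big(K(\chi A)-\Psi\big)=\tO(\nu^2M).
\]
For $\zeta=x_2$, they contribute
\[
\int\xi\,\pa_1\Psi+\int\chi\,\Xi\,\pa_1\varphi-a\int\chi A=\int w\,\pa_1\cN G+\int G\,\pa_1\cN w-a+\tO(\e M).
\]
The two integrals on the right cancel, because $\pa_1\cN$ is antisymmetric. Thus $\dot a+a=\tO(\e M+\nu^2)$.

Integrating these three equations, and using $\Pi=x_1+\tO(\e)$ on $\D$, we obtain
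\begin{equation}\label{mom}
\Big|\int w\Big|+\Big|\int xw\Big|\la\e M+\e\nu .
\end{equation}
By \eqref{ker} and \eqref{wt}, $|\cA-\cA_0(w)|\la\e\|w\|_*^2+|\int w|^2$. Lemma~\ref{coer}, \eqref{Abd} and \eqref{mom} therefore give $M^2\la\e M^2+\e\nu M+\e^2\nu^2$. For small $\e$ this means
\begin{equation}\label{M}
M\la\e\nu .
\end{equation}

\medskip\noindent\textbf{Step 5: closing the argument.}
Split the following integral at $|x-y|=\e^N$, with $N$ large. By \eqref{poly} and \eqref{M},
\begin{equation}\label{log}
\sup_{x\in\R^2}\int\frac{|w(y)|}{|x-y|}\,dy\le C\e^N\|w\|_\infty+C_N\ell^{1/2}\|w\|_2\la\e\nu .
\end{equation}
Hence $\na\varphi=\tO(\e\nu)$ on $\D$, and \eqref{Theta} gives $\na\Theta=\tO(\e\nu)$.

The Biot--Savart kernel of $\R^d$ is $O(|X-Y|^{-k-1})$. Its integral over a $k$-sphere $S$ is at most $C/\operatorname{dist}(X,S)$. Since $\chi\omega=\chi\bar\omega+w$ and $\chi\bar\omega\le2G$, estimate \eqref{log} gives
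\[
|u^\inn(X)|\le C\int\frac{\chi\omega(y)}{|x-y|}\,dy\le C .
\]
With (ii), this yields $\|u\|_\infty\le C$. Both bounds in \eqref{boot} have been improved. So the solution exists on $[0,T]$, and all the estimates hold there.

The field $\curl u^\inn$ is supported in $\mathcal B(t)$ and has $L^1(\R^d)$ norm $O(\e^{-k})$. Its integral is zero by symmetry. Hence $|u^\inn|\le C\e^{-k-1}|X-Ze_d|^{-d}$ for $|X-Ze_d|\ge4/\e$, which completes the proof of (i).

On $\{|x|\le1\}$ we have $(u_r,u_z)=\na^\perp\Psi_0+o(1)$ uniformly and $\omega=G+o(1)$ in $L^2$. This gives (iii). Finally, $\dot Z=\frac k{4\pi}\e\ell+O(\e)\ge\e$. \qed

\section{Proofs of Theorems~\ref{T1} and~\ref{T3}}\label{S3}

From now on $x\in\R^d$ and the viscosity is $1$. We write $\cP=(-\Delta)^{-1}\dv\dv$, and $\mathbb P$ for the Leray projection, so that $\mathbb P\dv Y=\dv Y+\na\cP Y$.

Call a solution of \eqref{NS} \emph{tame} if $u,\pa_tu,\na u,\na^2u,p,\na p$ are bounded. A tame solution satisfies \eqref{LEI} with equality. Tame solutions on adjacent time intervals can be joined if their velocities agree at the common time.

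\subsection{Returning to rest}
We use the null controllability of the heat equation on $\mathbb T=(\R/10\mathbb Z)^d$, due to Lebeau and Robbiano \cite{LeRo}, with the following cost bound (see \cite{Mil}). Let $\mathcal O\subset\mathbb T$ be open and nonempty, let $0<\theta\le1$, and let $f_0\in L^2(\mathbb T)$. Then there is $g$, vanishing outside $\mathcal O\times(0,\theta)$ and with $\|g\|_{L^2}\le e^{C/\theta}\|f_0\|_{L^2}$, such that the solution of
\[
(\pa_t-\Delta)f=g,\qquad f(0)=f_0
\]
satisfies $f(\theta)=0$. We pass to the nonlinear problem by an iteration in time, in the spirit of \cite{LTT}.

\begin{lemma}\label{ctrl}
Let $J=d+3$ and $\theta,\delta\in(0,1]$. If $v_0$ is divergence free in $B_2$ and $\|v_0\|_{C^{J+1}(B_2)}$ is sufficiently small, then there is a tame solution $(v,p)$ in $B_1\times(0,\theta)$ with
\[
v(0)=v_0,\qquad v(\theta)=0,\qquad |v|+|\na v|+|p|\le\delta .
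\]
\end{lemma}

\begin{proof}
Fix $\eta\in C_c^\infty(B_2)$ equal to $1$ on $B_1$. In $B_2$ we have $v_0=\dv\mathsf M$ for the antisymmetric matrix
\[
\mathsf M_{ij}=\int_0^1\lambda^{d-2}\big(x_jv_{0,i}(\lambda x)-x_iv_{0,j}(\lambda x)\big)\,d\lambda .
\]
Replacing $v_0$ by $\dv(\eta\mathsf M)$, we may assume that $v_0$ is divergence free on $\mathbb T$, has mean zero, and is small in $H^J(\mathbb T)$.

We first describe one step, of length $\sigma\le1$. Write $v_0=\dv\mathsf A_0$, where $(\mathsf A_0)_{ij}=\Delta^{-1}(\pa_jv_{0,i}-\pa_iv_{0,j})$. Steer the entries of $\mathsf A_0$ to zero in time $\sigma$, using heat controls supported outside $B_3$. This gives an antisymmetric matrix $\mathsf A(t)$. The difference $\mathsf A-e^{t\Delta}\mathsf A_0$, extended by zero to $t<0$, solves the heat equation in $B_3$. By interior estimates, its $C^{J+1}(B_2\times[0,\sigma])$ norm is at most $e^{C/\sigma}\|v_0\|_{L^2}$. Put
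\[
y=\dv\big(\eta\mathsf A+(1-\eta)(1-t/\sigma)e^{t\Delta}\mathsf A_0\big).
\]
This field is divergence free, has mean zero, and solves the heat equation in $B_1$. Moreover
\[
y(0)=v_0,\qquad y(\sigma)=0,\qquad \|y\|_{C_tH^J}\le e^{C/\sigma}\|v_0\|_{H^J}.
\]
If this last bound is small, the contraction principle in $C_tH^J$ solves
\[
v(t)=y(t)-\int_0^te^{(t-t')\Delta}\,\mathbb P\dv(v\otimes v)\,dt',\qquad \|v\|_{C_tH^J}\le2\|y\|_{C_tH^J}.
\]
With $p=\cP(v\otimes v)$, the pair $(v,p)$ solves \eqref{NS} in $B_1$. The field $v(\sigma)$ is divergence free with mean zero, and $\|v(\sigma)\|_{H^J}\le e^{C/\sigma}\|v_0\|_{H^J}^2$.

Now repeat this step on consecutive intervals of lengths $6\theta/(\pi j)^2$, $j\ge1$, which sum to $\theta$. The norms $\kappa_j$ of the successive initial values satisfy $\kappa_{j+1}\le e^{C_1j^2}\kappa_j^2$. Hence $\kappa_j\le(C_2\kappa_1)^{2^{j-1}}$, where $C_1,C_2$ depend on $\theta$. If $\kappa_1$ is small, then $e^{C_1j^2}\kappa_j$ is uniformly small and tends to zero. So every step can be carried out, $\|v\|_{C_tH^J}$ is as small as we wish, and $v(t)\to0$ as $t\to\theta$. Tameness follows from Sobolev embedding and the equation.
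\end{proof}

\subsection{One pulse}

\begin{proposition}\label{pulse}
Let $d\ge3$, $x_*\in B_1$ and $\delta>0$, and let $I$ be a compact interval of positive length. Let $\mathcal S$ be a finite set of pairs $(q,m)\in[1,\infty]^2$ with $2/q+d/m>2$. There is a tame solution $(u,p)$ in $B_1\times\R$, vanishing for $t\notin I$, such that:
\begin{enumerate}
\item[(1)] $\|u\|_{L^q_tL^m_x}\le\delta$ for all $(q,m)\in\mathcal S$;
\item[(2)] $\|p\|_{L^{q/2}_tL^{m/2}_x}\le\delta$ for all $(q,m)\in\mathcal S$ with $q\ge2$ and $m>2$;
\item[(3)] $\|\na u\|_{L^2}\le\delta$, if $d\ge5$;
\item[(4)] each of $|u|$ and $|\curl u|$ exceeds $1/\delta$ on a nonempty open subset of $B_\delta(x_*)\times I$.
\end{enumerate}
\end{proposition}

\begin{proof}
Every pair in $\mathcal S$ has $m<\infty$. By H\"older's inequality on $B_1$ we may assume $m>1$. If $d\ge5$, we add the admissible pair $(\infty,2)$ to $\mathcal S$. We will fix $n$ large and then let $\e\to0$.

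\emph{The flight.} Let $u_\e$ be the ring of Theorem~\ref{T4}. Put $L=\e^{3-n}$ and
\[
v(x,t)=\frac L\nu\,u_\e\Big(L(x-x_*+5e_d),\frac{L^2t}\nu\Big).
\]
This solves \eqref{NS} in $\R^d$ with pressure $\cP(v\otimes v)$. The centre $c(t)$ of the ring starts at $x_*-5e_d$. Since $Z(T)\ge\e^{2-n}\ge10L$, the centre passes through $x_*$ and reaches $x_*+5e_d$ at a time
\[
t_1\le\nu T/L^2=\e^{2n-5}.
\]
The rescaled outer part $v^\out$ is still negligible in every $H^j$. The inner part satisfies
\[
|v^\inn|\le C\lambda\big(1+|x-c(t)|/\varrho\big)^{-d},\qquad \lambda=\e^{3-2n},\quad\varrho=\e^{n-4}.
\]
Therefore
\[
\|v^\inn\|_{L^q(0,t_1;L^m(\R^d))}\le C\lambda\,t_1^{1/q}\varrho^{d/m}\le C\e^{\,n(2/q+d/m-2)-4d-2}.
\]
Fix $n>4d$ so that this exponent is positive for every pair in $\mathcal S$. Then the norms in (1), taken over $(0,t_1)$, tend to zero with $\e$. The norms in (2) tend to zero by the Calder\'on--Zygmund inequality. The norm in (3) tends to zero by the energy identity on $\R^d$. Property (4) follows from Theorem~\ref{T4}(iii) at the time when $c(t)=x_*$.

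\emph{Starting and stopping.} At the times $0$ and $t_1$ we have $|c(t)|\ge4$. So $v^\inn$ is harmonic in $B_3$, and it is bounded there by $C\lambda\varrho^d=C\e^{(d-2)n+3-4d}$. Hence $v(0)$ and $v(t_1)$ tend to zero in every $C^j(B_2)$.

Moreover, $v(0)$ is curl free in $B_3$. So $v(0)=\na\mathfrak h$ there, with $\mathfrak h$ harmonic and $\mathfrak h(0)=0$. On the first third of $I$ we use Serrin's solution \cite{Ser}
\[
u=\zeta(t)\na\mathfrak h,\qquad p=-\zeta'(t)\mathfrak h-\tfrac12\zeta(t)^2|\na\mathfrak h|^2,
\]
where $\zeta$ increases linearly from $0$ to $1$. We then follow $v$ for the time $t_1$. Finally, we return to zero by Lemma~\ref{ctrl}, with $\theta=\min(1,|I|/3)$. The contributions of the first and last stages to (1)--(3) tend to zero with $\e$.
\end{proof}

\subsection{Proof of Theorem~\ref{T1}}
Choose a countable set $\Sigma_0\subset\Sigma$ that meets $(t-\eta,t]$ for every $t\in\Sigma$ and $\eta>0$. For instance, take a countable dense subset together with the points of $\Sigma$ that are isolated from the left. Let $(x_j,t_j)_{j\ge1}$ run through $(\mathbb Q^d\cap B_1)\times\Sigma_0$, taking each value infinitely often.

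Since $\Sigma$ is closed and nowhere dense, we can inductively choose pairwise disjoint compact intervals of positive length
\[
I_j\subset\big((t_j-1/j,\,t_j)\cap(-1,0)\big)\setminus\Sigma .
\]
Indeed, $t_j$ has positive distance from $I_1\cup\dots\cup I_{j-1}$.

Let $m_j=(d+2)/2-1/j$. Let $(u_j,p_j)$ be the pulse of Proposition~\ref{pulse} for the point $x_j$, the interval $I_j$, the tolerance $2^{-j-2}\delta$, and the pairs
\[
(\infty,2),\qquad(3,3),\qquad(m_j,m_j).
\]
The first two pairs are admissible precisely because $d>4$.

Put $u=\sum u_j$ and $p=\sum p_j$. The series converge in all the norms in (b) and (c), and the bound in (b) holds. The time supports are disjoint, so the partial sums are tame solutions. The convergence is strong enough to pass to the limit in \eqref{NS} and in the local energy equality. It also gives $u\in C_tL^2_x$.

The intervals $I_j$ accumulate only on $\Sigma$. Hence $u=0$ near $t=-1$, and $u$ is locally bounded outside $B_1\times\Sigma$. Now let $z\in B_1\times\Sigma$ and $\rho>0$. Then $Q_\rho(z)$ contains $B_{2^{-j-2}\delta}(x_j)\times I_j$ for infinitely many $j$. By Proposition~\ref{pulse}(4), $u$ and $\curl u$ are not essentially bounded there. \qed

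\subsection{Proof of Theorem~\ref{T3}}
Apply Proposition~\ref{pulse} with $x_*=0$, $I\subset(-\frac14,0)$, $\delta\to0$, and the pairs $(q,m)$, $(\infty,1)$ and $(2,\frac52)$. All three are admissible for $d\ge3$, and the last one controls $\|p\|_{L^1}$. For the final assertion, add $(q,m)$ to the pairs used in the proof of Theorem~\ref{T1}. \qed

\section{Proof of Theorem~\ref{T2}}\label{S4}

The classical proofs iterate the energy inequality on cylinders that shrink to a point. We instead keep the cylinders of unit size and show that the energy at frequency $2^j$ decays rapidly in $j$. As in \cite{Kwon}, the pressure is removed by applying a linear operator to the equation. Here that operator is the identity minus a radial mollifier.

Fix a radial $\kappa\in C_c^\infty(B_1)$ with integral $1$ and vanishing moments of orders $1,\dots,d+1$. Let $S_j$ be convolution in $x$ with $2^{jd}\kappa(2^jx)$. By the mean value property, $1-S_j$ annihilates harmonic functions. Also $|1-\hat\kappa(\xi)|\le C\min(1,|\xi|^{d+2})$. So, for $\frac12\le R$, $R+2^{-j}\le R'\le1$, and integers $0\le s\le d+2$ and $s'\ge s$,
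\begin{equation}\label{moll}
\|(1-S_j)f\|_{L^2(B_R)}\le C2^{-js}\|f\|_{H^s(B_{R'})},\qquad
\|S_jf\|_{H^{s'}(B_R)}\le C2^{j(s'-s)}\|f\|_{H^s(B_{R'})}.
\end{equation}
Write $\cE(w;R)=\|w\|_{L^\infty_tL^2_x(Q_R)}+\|\na w\|_{L^2(Q_R)}$. Note that $H^d\subset W^{1,\infty}$, since $d\ge3$.

\begin{lemma}\label{cacc}
Let $q,m$ be as in Theorem~\ref{T2}, and let $(u,p)$ be suitable in $Q_1$ with $\|u\|_{L^q_tL^m_x(Q_1)}\le1$. Let $\frac12\le R<R'\le\frac34$ and $2^{1-j}\le R'-R$. Put $v=S_ju$ and $w=u-v$, and assume $\|v\|_{L^2_tH^d_x(Q_{R'})}\le1$. Then
\[
\cE(w;R)\le C(R'-R)^{-\beta}N+CF,
\]
where $C$ and $\beta$ depend only on $d,q,m$, and, with all norms taken over $Q_{R'}$,
\[
N=\|w\|_{L^2},\qquad F=2^{j(1+d/2)}N^2+\|v\|_{L^2_tH^d_x}\big(2^jN+2^{-j(d+2)}\|v\|_{L^2_tH^{d+3}_x}\big).
\]
\end{lemma}

\begin{proof}
Let $R''=(R+R')/2$. Let $\tilde v$ be the Stein extension of $v|_{B_{R'}}$ to $\R^d$, and put
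\[
Y=\mathbf 1_{B_{R'}}(w\otimes w+v\otimes w+w\otimes v).
\]
For a.e.\ $t$, the function $p-\cP(Y+\tilde v\otimes\tilde v)$ is harmonic in $B_{R'}$. So $1-S_j$ annihilates it in $B_{R''}$. Applying $1-S_j$ to \eqref{NS}, we find in $Q_{R''}$
\[
\pa_tw-\Delta w+u\cdot\na w+w\cdot\na v+\na\cP Y=f,\qquad f:=S_j\mathbb P\dv Y-(1-S_j)\mathbb P\dv(\tilde v\otimes\tilde v).
\]
Plancherel's theorem and the product estimate $\|\tilde v\otimes\tilde v\|_{H^{d+3}}\le C\|\tilde v\|_{\infty}\|\tilde v\|_{H^{d+3}}$ give $\|f\|_{L^1_tL^2_x}\le CF$.

The field $v$ has bounded spatial derivatives, and $\pa_tv\in L^{3/2}_tC^1_x$. So $v$ times a cutoff is an admissible test function in \eqref{NS}. Combining the resulting identity with \eqref{LEI} and the energy identity for $v$ gives
\begin{equation}\label{LEIw}
(\pa_t-\Delta)\tfrac12|w|^2+|\na w|^2+\dv\big(\tfrac12|w|^2u+w\,\cP Y\big)+w\cdot(w\cdot\na v)\le f\cdot w .
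\end{equation}

Let $R\le\rho<\rho'\le R''$, and put $\sigma=\rho'-\rho$ and $E=\cE(w;\rho')$. Test \eqref{LEIw} with a standard cutoff that equals $1$ on $Q_\rho$ and vanishes outside $Q_{(\rho+\rho')/2}$. The terms containing $v$, including those in $\cP Y$, contribute at most $C\sigma^{-1}NE$.

The rest of the pressure has two parts. The part $\cP(\mathbf 1_{B_{\rho'}}w\otimes w)$ is estimated in $L^{3/2}$ by the Calder\'on--Zygmund inequality. The part $\cP(\mathbf 1_{B_{R'}\setminus B_{\rho'}}w\otimes w)$ is bounded by $C\sigma^{-d}\|w(t)\|_{L^2(B_{R'})}^2$ on the support of the cutoff. Since $q,m\ge2$, we have $N\le C$. We obtain
\[
\cE(w;\rho)^2\le C\sigma^{-d-1}\Big(N^2+NE+\int_{Q_{\rho'}}|w|^3\Big)+CFE .
\]

Let $\gamma=1-\frac1q-\frac d{2m}>0$, and let $q',m'$ be the conjugate exponents of $q,m$. As in \cite{HWZ,Kwon}, we use the inequality $\|w\|_{L^{2m'}}\le C\|w\|_{L^2}^{1-d/(2m)}\|w\|_{H^1}^{d/(2m)}$ and H\"older's inequality in time:
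\[
\int_{Q_{\rho'}}|w|^3\le\|w\|_{L^q_tL^m_x(Q_{\rho'})}\|w\|_{L^{2q'}_tL^{2m'}_x(Q_{\rho'})}^2\le CN^{2\gamma}E^{2-2\gamma}.
\]
Young's inequality now gives
\[
\cE(w;\rho)^2\le\tfrac12\cE(w;\rho')^2+C(\rho'-\rho)^{-2\beta}N^2+CF^2 .
\]
Since $\cE(w;R'')$ is finite, the standard iteration lemma \cite[Ch.~V, Lemma~3.1]{Gia} removes the first term on the right.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Put $w_j=u-S_ju$ and $R_j=\frac12+\frac1j$. We claim that, for a small $\delta>0$,
\begin{equation}\label{ind}
\cE(w_j;R_j)\le\delta\,2^{-dj}\qquad\text{for all }j\ge20 .
\end{equation}
We will choose $\delta$ and an integer $j_1\ge22$ depending only on $d,q,m$, and then choose $\e_0$. For fixed $j$ and $R'=\frac34$, the quantities $N$, $F$ and $\|v\|_{L^2_tH^d_x}$ in Lemma~\ref{cacc} tend to zero with $\e_0$. So, for small $\e_0$, \eqref{ind} holds for $20\le j\le j_1$. We may also assume $\|S_{20}u\|_{L^2_tH^{d+3}_x(Q_{3/4})}\le\delta$.

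Let $j>j_1$ and assume \eqref{ind} for all smaller indices. The constants below do not depend on $j$, $j_1$ or $\delta$. Put $R'=R_j+\frac13j^{-2}$ and $\widehat R=R_j+\frac23j^{-2}$. Since the mollifiers commute,
\begin{equation}\label{tel}
S_{j-1}u=S_{20}u+\sum_{i=20}^{j-2}\big(S_{i+1}w_i-S_iw_{i+1}\big).
\end{equation}
For the indices in this sum, $R_{i+1}-\widehat R\ge\frac13(i+2)^{-2}\ge2^{-i}$. By \eqref{moll} and \eqref{ind}, the $i$th term has norm at most $C\delta2^{(s-1-d)i}$ in $L^2_tH^s_x(Q_{\widehat R})$, for $1\le s\le d+3$. So $g=S_{j-1}u$ satisfies, on $Q_{\widehat R}$,
\[
\|g\|_{L^2_tH^d_x}\le C\delta,\qquad\|g\|_{L^2_tH^{d+2}_x}\le C\delta2^j,\qquad\|g\|_{L^2_tH^{d+3}_x}\le C\delta2^{2j}.
\]
Now apply \eqref{moll} to the two terms of $u=g+w_{j-1}$. On $Q_{R'}$ we get
\[
\|w_j\|_{L^2}\le C\delta2^{-(d+1)j},\qquad\|S_ju\|_{L^2_tH^d_x}\le C\delta,\qquad\|S_ju\|_{L^2_tH^{d+3}_x}\le C\delta2^{2j}.
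\]
If $C\delta\le1$, Lemma~\ref{cacc} applies with $F\le C\delta^22^{-dj}$. It gives
\[
\cE(w_j;R_j)\le C\big(j^{2\beta}2^{-j}+\delta\big)\,\delta\,2^{-dj}.
\]
Choosing $\delta$ small and $j_1$ large proves \eqref{ind}.

By the $L^\infty_tL^2_x$ part of \eqref{ind}, the $i$th term in \eqref{tel} has norm at most $C\delta2^{(1-d/2)i}$ in $L^\infty_tW^{1,\infty}_x(Q_{1/2})$. These bounds are summable because $d\ge3$. Letting $j\to\infty$ gives
\[
\|u-S_{20}u\|_{L^\infty_tW^{1,\infty}_x(Q_{1/2})}\le C .
\]
Finally, $\|S_{20}u(t)\|_{W^{1,\infty}(B_{1/2})}\le C\|u(t)\|_{L^1(B_1)}$.
\end{proof}

\end{document}
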